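\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{definition}{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\DHJ}{\mathrm{DHJ}}
\newcommand{\MDHJ}{\mathrm{MDHJ}}
\newcommand{\HJ}{\mathrm{HJ}}

\begin{document}

\title{The density Hales--Jewett theorem on four letters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The density Hales--Jewett theorem says that a subset of $\{1,\dots,k\}^n$ of density $\delta$ contains a combinatorial line once $n$ is large enough. Polymath's proof requires $n$ to be a tower of 2s of height $O(1/\delta^2)$ when $k=3$, and an iterated tower when $k=4$. We show that for $k=4$ a single tower of height $O(\log\log(1/\delta))$ is enough. The proof has two parts. We first show that dense subsets of $\{1,2,3\}^n$ contain $d$-dimensional subspaces for a value of $n$ that involves only a bounded number of exponentials, however large $d$ is. We then replace the usual density-increment iteration by an argument that squares the density in each round. The first part also shows that the Hales--Jewett number for four letters and $r$ colours is at most a bounded number of exponentials of $r$.
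\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the results}

Write $[k]$ for $\{1,\dots,k\}$. A \emph{combinatorial line} in $[k]^n$ is specified by a word $\ell\in([k]\cup\{*\})^n$ that contains at least one $*$. Its points are the words $\ell_1,\dots,\ell_k$, where $\ell_a$ is the result of replacing every $*$ by $a$. Hales and Jewett \cite{HJ63} proved that every $r$-colouring of $[k]^n$ has a monochromatic line if $n$ is large enough. Furstenberg and Katznelson \cite{FK91} proved that every subset of density at least $\delta$ contains a line if $n$ is large enough. Let $\HJ(k,r)$ and $\DHJ(k,\delta)$ be the least values of $n$ that work. All larger values then work as well.

Let $E_0(s)=s$ and $E_{h+1}(s)=2^{E_h(s)}$, and let $T(h)=E_{\lceil h\rceil}(1)$ be the tower function. Logarithms are to base 2. Our main result is the following.

\begin{theorem}\label{main}
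There is an absolute constant $C$ such that, for every $0<\delta\leq1/4$,
\[
\DHJ(4,\delta)\leq T\bigl(C\log\log(1/\delta)\bigr).
\]
\end{theorem}

Equivalently, for large $n$ a subset of $[4]^n$ with no line has density at most $\exp(-\exp(c\log^*n))$, where $c>0$ is absolute.

Theorem \ref{main} is the combination of two results. Let $\MDHJ(k,d,\delta)$ be the least $n$ such that every subset of $[k]^n$ of density at least $\delta$ contains a $d$-dimensional combinatorial subspace. (The definition of a subspace is recalled in \S\ref{notation}.)

\begin{theorem}\label{three}
There is an absolute constant $h$ such that $\MDHJ(3,d,\delta)\leq E_h(d+1/\delta)$ for all $d$ and $\delta$.
\end{theorem}

\begin{theorem}\label{general}
Let $k\geq3$, and suppose that there is $h$ such that $\MDHJ(k-1,d,\delta)\leq E_h(d+1/\delta)$ for all $d$ and $\delta$. Then there is $C$ such that $\DHJ(k,\delta)\leq T(C\log\log(1/\delta))$ for every $0<\delta\leq1/4$.
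\end{theorem}

For colourings, the proof of Theorem \ref{three} gives a tower of bounded height.

\begin{theorem}\label{colouring}
There is an absolute constant $h$ such that $\HJ(4,r)\leq E_h(r)$ for every $r$.
\end{theorem}

\subsection{Earlier work, and what remains open}

The first bounds for $\DHJ(k,\delta)$ are due to Polymath \cite{Pol12}. They are $T(O(1/\delta^2))$ for three letters, and they climb one level of the Ackermann hierarchy with each further letter. For four letters the bound is therefore of wowzer type: it is an iterate of $T$, with a number of iterations that grows as $\delta$ decreases. The shorter proof of Dodos, Kanellopoulos and Tyros \cite{DKT14} gives bounds of the same kind. Shelah \cite{She26} has recently obtained a primitive recursive bound for all $k$. It lies in the Grzegorczyk class $\mathcal E^5$, which is the class of the wowzer function.

For three letters, Bhangale, Khot, Liu and Minzer \cite{BKLM} proved that a set with no line has density $O((\log\log\log\log n)^{-c})$. Inserting this into Polymath's argument does not bring the bound for four letters down to a tower. That argument uses subspaces of $[3]^n$, and the standard way to obtain a $d$-dimensional subspace is to apply the theorem on lines $d$ times at ever smaller densities. This costs a tower of height proportional to $d$, which is then iterated. Theorem \ref{three} removes this loss.

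For colourings, Conlon \cite{Con22} showed that $\HJ(3,r)$ is at most doubly exponential in $r$. Shelah's inductive step \cite{She88} then bounds $\HJ(4,r)$ by a tower whose height grows with $r$. As far as we know, Theorem \ref{colouring} is the first bound of fixed height. Its counterpart for three-dimensional corners in a grid is due to Jaber, Liu, Lovett, Ostuni and Sawhney \cite{JLLOS}.

What one would really like is a tower of bounded height in $1/\delta$ for every fixed $k$. We have not achieved this. The height in Theorem \ref{main} is still unbounded, although it grows slowly, and we obtain no unconditional density bound for five or more letters. The known lower bounds \cite{Pol10} are only quasipolynomial in $1/\delta$.

\subsection{Subspaces and insensitive sets}\label{notation}

An \emph{$m$-dimensional subspace} of $[k]^n$ is a map $V\colon[k]^m\to[k]^n$ such that each coordinate of $V(x)$ is either a constant or one of the $x_i$, and each $x_i$ occurs at least once. We sometimes identify $V$ with its image. Compositions of subspaces are subspaces. We identify sets with their indicator functions, so $A\circ V$ is the set $V^{-1}(A)$. The letter $\mu$ always denotes the uniform measure, and $\mu(f)$ is the mean of $f$.

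As in \cite{Pol12}, a set or function is \emph{$ij$-insensitive} if it is unaffected by changing any $i$s of a word into $j$s or any $j$s into $i$s. This property is preserved by complements, by intersections and by composition with subspaces. A \emph{cell} is an intersection of insensitive sets, where different sets may use different pairs $ij$.

We call a quantity \emph{tame in $s$} if it is at most $E_h(s)$ for a constant $h$. In \S3 this constant is absolute. In \S\S4--6 it may depend on $k$ and on the constant in the hypothesis of Theorem \ref{general}. A composition of a bounded number of tame bounds is tame.

\subsection{The strategy}

In Polymath's proof, a set with no line has increased density on a cell, the cell is almost partitioned into subspaces, and the argument restarts in one of them. Each restart costs at least one exponential, so there are two ways to save: one can avoid restarting, or one can restart less often.

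For three letters we avoid restarting. Following Shkredov \cite{Shk06} and Bhangale, Khot, Liu and Minzer \cite{BKLM}, we measure density relative to a cell and keep the cell pseudorandom. The additional point is that the cell can be kept even after a line has been found. The set of ways to extend that line has very small density, but its density relative to a new cell is polynomial in the old relative density. So we can find $d$ wildcard sets one after another without building a tower.

For four letters we restart less often. Suppose that the theorem is known at density $\delta$, and that $A$ has density $16\delta^2$ and contains no line. Then $A$ has density less than $\delta$ on every large subspace, and hence density at most about $\delta$ on every cell. So the cells on which $A$ is reasonably dense must cover a proportion at least about $\delta$ of the space. We now use the theorem at density $\delta$ \emph{a second time}, to find many lines in the union of these cells, and a regularity argument transfers them to $A$. The two uses are in parallel, so only a bounded number of exponentials is needed to get from $\delta$ to $16\delta^2$.

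\section{Random subspaces that are hard to detect}

We shall often pass to a random subspace, and we need this to have almost no effect on averages.

\begin{definition}
Let $\nu$ be a probability distribution on $[k]$. A random $m$-dimensional subspace $V$ of $[k]^n$ is \emph{$(\nu,\eta)$-even} if, for every $x\in[k]^m$, the distribution of $V(x)$ is within $\eta$ of $\nu^n$ in total variation distance. If $\nu$ is uniform, we call $V$ \emph{$\eta$-even}.
\end{definition}

In that case $\E\,\mu(f\circ V)$ is within $2\eta$ of $\nu^n(f)$ whenever $|f|\leq1$, and within $\eta$ of it whenever $0\leq f\leq1$.

To \emph{hide} a word $u$ of length $r$ in $[k]^n$, we choose a uniformly random injection $\pi\colon[r]\to[n]$, put $u_i$ in position $\pi(i)$, and fill the other positions independently according to $\nu$. Unless we say otherwise, $\nu$ is uniform. The next lemma is a version of the measure-transfer estimates in \cite{Pol12}.

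\begin{lemma}\label{hide}
Suppose that $\nu(a)\geq\beta$ for every $a\in[k]$, and that $r\leq n/2$. If a word $u\in[k]^r$ is hidden in $[k]^n$, then the resulting distribution is within $r/\sqrt{\beta n}$ of $\nu^n$.
\end{lemma}

\begin{proof}
If $r=1$, the density of this distribution with respect to $\nu^n$ is $N/(n\nu(u_1))$, where $N$ is the number of coordinates equal to $u_1$. This density has mean 1 and variance at most $1/(\beta n)$, so the distance is at most $1/(2\sqrt{\beta n})$.

In general, insert the letters one at a time. Conditional on $\pi(1),\dots,\pi(i-1)$, inserting the $i$th letter is an instance of the case $r=1$ with at least $n/2$ coordinates. The total distance is therefore at most $r/(2\sqrt{\beta n/2})$.
\end{proof}

The lemma also applies if $u$ is random and independent of the hiding.

We also need even subspaces on which a given product of phases is almost constant. They are obtained by merging coordinates with similar phases, as in \cite{BKLM6,BKLM}. Write $e(\theta)=e^{2\pi i\theta}$.

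\begin{lemma}\label{phases}
Let $\nu$ be a distribution on $[3]$ that gives each letter probability at least $1/4$. Let $t$ be a positive integer, let $K$ be a set of size at least $2t^7$, and define a function on $[3]^K$ by $P(x)=e(\sum_{c:x_c=1}\theta_c)$, where $\theta_c\in\mathbb R/\mathbb Z$. Then there is a $(\nu,2t^5|K|^{-1/2})$-even random $t$-dimensional subspace $V$ of $[3]^K$ such that $P\circ V$ is always within $4\pi/t$ of a constant of modulus $1$.
\end{lemma}

\begin{proof}
There is a set $K_0\subset K$ of size at least $|K|/t^4$ such that all $\theta_c$ with $c\in K_0$ lie in one arc of length $t^{-4}$. Let $\theta$ be a point of this arc. By Dirichlet's theorem there is $1\leq q\leq t^2$ such that $q\theta$ is within $t^{-2}$ of 0. The sum of any $q$ of the $\theta_c$ with $c\in K_0$ is then within $2t^{-2}$ of 0.

Take $t$ random disjoint $q$-element subsets of $K_0$ as wildcard sets, and fill all other coordinates independently according to $\nu$. The values of $P\circ V$ are within $4\pi/t$ of $P(V(2,\dots,2))$. Since $tq\leq t^3\leq|K_0|/2$, Lemma \ref{hide} applied to the coordinates in $K_0$ shows that $V$ is even, with error at most $2t^3|K_0|^{-1/2}\leq2t^5|K|^{-1/2}$.
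\end{proof}

\section{Finding subspaces over three letters}

The one deep result that we use in this section is the local inverse theorem of Bhangale, Khot, Liu and Minzer \cite[Theorem 2]{BKLM6}. We need it for a single distribution. Let $z$ be uniform on $\{1,2,3,*\}^s$. Let $\xi\in\{0,1\}^s$ record the positions where $z$ is $1$ or $*$, let $\zeta\in\{0,1\}^s$ record the positions where $z$ is $2$ or $*$, and let $w\in[3]^s$ be $z$ with every $*$ replaced by 3. In each coordinate, $(\xi,\zeta,w)$ is uniform on
\[
\{(1,0,1),\ (0,1,2),\ (0,0,3),\ (1,1,3)\}.
\]
The projection of this set to any two of the three positions is the edge set of a connected bipartite graph. This is the hypothesis of the inverse theorem, which therefore gives the following statement.

\begin{theorem}[\cite{BKLM6}]\label{inverse}
For each $0<\epsilon\leq1/2$ there is $\gamma=\gamma(\epsilon)\in(0,1]$, with $\gamma\geq\exp(-\epsilon^{-O(1)})$, that has the following property. Let $f,g,h$ be functions bounded by $1$ such that $|\E f(\xi)g(\zeta)h(w)|\geq\epsilon$. Form $K\subset[s]$ by including each element independently with probability $\gamma$, and fix the coordinates of $\xi$ outside $K$ uniformly at random. Then with probability at least $\gamma$ there are functions $P_c\colon\{0,1\}\to\mathbb C$, bounded by $1$, such that
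\[
\Bigl|\E_{\xi|_K}\,f(\xi)\prod_{c\in K}P_c(\xi_c)\Bigr|\geq\gamma .
\]
\end{theorem}

We may assume that every $P_c(a)$ has modulus 1. Indeed, each point of the unit disc is the mean of a random point of the unit circle, and we can make these random choices independently for all $c$ and $a$.

\subsection{A random line}\label{randomline}

Let $m$ and $L$ be positive integers, and let $s=\lfloor m^{1/4}\rfloor$. A \emph{unit} is a random word that consists of a single $*$ followed by three independent \emph{segments}. The segments are uniformly distributed on
\[
\{1,2,3,*\}^s,\qquad\{1,2,*\}^s\qquad\text{and}\qquad\{1,2,3\}^s,
\]
respectively. The first will be used for the inverse theorem, the second for a density increment, and the third for adding a dimension to a subspace.

Concatenate $L$ independent units and hide the result in $[3]^m$. For $x\in[3]^L$, let $U(x)$ be the word obtained by replacing each $*$ of the $b$th unit by $x_b$. Then $U$ is a random $L$-dimensional subspace. By Lemma \ref{hide}, it is $O(Lm^{-1/4})$-even when $m$ is large compared with $L$.

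For fixed $0\leq i<j\leq L$, let $\ell$ be the random line given by
\[
\ell_a=U(1^i\,a^{j-i}\,2^{L-j}).
\]
The stars of the $j$th unit are among the wildcards of $\ell$. When we speak of the three segments of $\ell$, we mean those of the $j$th unit.

\begin{lemma}\label{biased}
Let $0<\epsilon,\eta\leq1/2$ and let $\gamma=\gamma(\epsilon)$. There is $m_0$, tame in $L+1/\epsilon+1/\eta$, such that for all $m\geq m_0$ the subspace $U$ is $\eta$-even and the following holds for every choice of $i<j$. Let $f,g,h\colon[3]^m\to[-1,1]$, where $f$ is $23$-insensitive and $g$ is $13$-insensitive, and suppose that
\[
|\E f(\ell_1)g(\ell_2)h(\ell_3)|\geq2\epsilon .
\]
Then there is an $\eta$-even random subspace $V$ of $[3]^m$, of dimension at least $m^{1/100}$, such that $\E|\mu(f\circ V)|\geq\epsilon\gamma^2/4$. The same is true with $g$ in place of $f$.
\end{lemma}

\begin{proof}
Condition on everything except the first segment $z$ of $\ell$. Then $f(\ell_1)$ is a function of $\xi$, $g(\ell_2)$ is a function of $\zeta$, and $h(\ell_3)$ is a function of $w$. With probability at least $\epsilon$, the conditional expectation of their product has modulus at least $\epsilon$.

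Choose a random set $K$ of positions in the first segment, as in Theorem \ref{inverse}. Let $\omega$ consist of $K$ together with all the random choices except $z|_K$. Given $\omega$, the restriction of $\ell_1$ to $K$ has distribution $\nu^K$, where $\nu=(1/2,1/4,1/4)$, and the rest of $\ell_1$ is fixed. By Chebyshev's inequality, $|K|\geq\gamma s/2$ except with probability at most $4/(\gamma s)$.

Call $\omega$ \emph{good} if $|K|\geq\gamma s/2$ and there is a function $P$ of the form considered in Lemma \ref{phases} such that
\[
\bigl|\E\bigl[f(\ell_1)P(\ell_1|_K)\bigm|\omega\bigr]\bigr|\geq\gamma .
\]
By Theorem \ref{inverse}, $\omega$ is good with probability at least $\epsilon\gamma-4/(\gamma s)$. For large $m$ this is at least $\epsilon\gamma/2$.

Let $t=\lfloor s^{1/20}\rfloor$. For large $m$ we have $t\geq m^{1/100}$ and $2t^7\leq\gamma s/2$. If $\omega$ is good, let $V$ be the random subspace given by Lemma \ref{phases}, with the coordinates outside $K$ fixed as they are in $\ell_1$. If $\omega$ is not good but $|K|\geq\gamma s/2$, do the same with $P=1$. In the remaining case let $V$ be any $t$-dimensional subspace.

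Put $\eta_1=2t^5(\gamma s/2)^{-1/2}$, which is $O(\gamma^{-1/2}s^{-1/4})$. For each $x$, the distribution of $V(x)$ is within $\eta_1+4/(\gamma s)$ of that of $\ell_1$, which is within $O(Lm^{-1/4})$ of uniform. So $V$ is $\eta$-even for large $m$. If $\omega$ is good, then
\[
\gamma\leq\E\bigl[\,|\mu(f\circ V)|\bigm|\omega\bigr]+4\pi/t+2\eta_1 ,
\]
and for large $m$ the last two terms add up to at most $\gamma/2$. Hence $\E|\mu(f\circ V)|\geq\epsilon\gamma^2/4$.

Each requirement that $m$ be large is met once $m$ exceeds a fixed power of $L+1/\epsilon+1/\eta+1/\gamma$. For $g$, the argument is the same with the letters 1 and 2 interchanged.
\end{proof}

\subsection{A density increment or a new wildcard set}

It is convenient to record the relative density and the size of a set in one linear inequality, since such an inequality survives averaging.

\begin{definition}
Let $\delta,\sigma>0$. A \emph{$(\delta,\sigma)$-configuration} in $[3]^n$ is a triple of sets $(A,X,Y)$ such that $X$ is $23$-insensitive, $Y$ is $13$-insensitive, $A\subset X\cap Y$, and
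\[
\mu(A)\geq\delta\,\mu(X\cap Y)+\sigma .
\]
\end{definition}

The inequality forces $A$ to be non-empty and $\delta$ to be less than 1.

Two features of the next proposition matter for the bounds. The new values of $\delta$ do not depend on $\sigma$, and the losses in $\sigma$ and in $n$ are polynomial.

\begin{proposition}\label{step}
There is $N$, tame in $1/\delta+1/\sigma$, with the following property. Let $(A,X,Y)$ be a $(\delta,\sigma)$-configuration in $[3]^n$, where $n\geq N^N$, and put $\sigma'=\delta^3\sigma^2/100$. Then there are $n'\geq n^{1/N}$ and sets $A',X',Y'\subset[3]^{n'}$ such that one of the following holds.

(i) The triple $(A',X',Y')$ is a $(\delta+\delta^3/12,\sigma')$-configuration, and $V(A')\subset A$ for some $n'$-dimensional subspace $V$.

(ii) The triple $(A',X',Y')$ is a $(\delta^3/8,\sigma')$-configuration, and $V([3]\times A')\subset A$ for some $(1+n')$-dimensional subspace $V$.
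\end{proposition}

\begin{proof}
Let $c$ be a small absolute constant, and put
\[
\epsilon=c\delta^3\sigma^2,\quad\lambda=4/\sigma,\quad L=\lceil16/\sigma\rceil,\quad\kappa=(\epsilon\gamma(\epsilon)^2/4)^2,\quad\eta=\kappa/(4\lambda+16).
\]
Then $\eta\leq\epsilon$ and $\eta\leq\sigma/40$. Let $m_0$ be given by Lemma \ref{biased}, and enlarge it if necessary so that $\lfloor m^{1/4}\rfloor\geq m^{1/5}$ for $m\geq m_0$. Let $R=\lceil2\lambda/\kappa\rceil$ and $N=\max\{m_0,5\cdot100^R\}$.

We shall replace the triple at most $R$ times by its composition with a subspace, keeping the names $A$, $X$ and $Y$. Each replacement takes the dimension from $m$ to at least $m^{1/100}$. So the current dimension $m$ always satisfies $m\geq n^{5/N}$, and in particular $m\geq m_0$. Throughout, we shall have $\Phi\geq4$, where
\[
\Phi=\lambda\bigl(\mu(A)-\delta\mu(X\cap Y)\bigr)+\mu(X)^2+\mu(Y)^2 .
\]
This is true at the start. Write $a=\mu(A)$, $b=\mu(X\cap Y)$, $p=\mu(X)$ and $q=\mu(Y)$. The inequality $\Phi\geq4$ implies that $a-\delta b\geq\sigma/2$. Hence $b\geq a\geq\sigma/2$, and the relative density $\rho=a/b$ is at least $\delta$.

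\medskip\noindent\emph{Choosing the line.} Let $Z$ be the number of $i\in\{0,\dots,L\}$ such that $U(1^i2^{L-i})\in A$. Since $\eta\leq a/20$ and $L+1\geq8/a$,
\[
\E Z(Z-1)\geq(L+1)^2(a-\eta)^2-(L+1)(a+\eta)\geq\tfrac34(L+1)^2a^2 .
\]
So we can fix $i<j$ such that the line $\ell$ of \S\ref{randomline} satisfies
\begin{equation}\label{pairs}
\E A(\ell_1)A(\ell_2)\geq3a^2/4 .
\end{equation}

\medskip\noindent\emph{Making the cell pseudorandom.} Suppose that the hypothesis of Lemma \ref{biased} holds for some $f,g,h$ with $f=X-p$, and let $V$ be the resulting random subspace. Then
\[
\E\mu(X\circ V)^2=p^2+2p\,\E\mu(f\circ V)+\E\mu(f\circ V)^2\geq p^2-4\eta+\kappa .
\]
Likewise $\E\mu(Y\circ V)^2\geq q^2-4\eta$, and the first term of $\Phi$ falls by at most $2\lambda\eta$ on average. So for some $V$, composing the triple with $V$ increases $\Phi$ by at least $\kappa-(2\lambda+8)\eta=\kappa/2$. We make this replacement and choose $i$ and $j$ again. We do the same if the hypothesis holds with $g=Y-q$.

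Since $4\leq\Phi\leq\lambda+2$, this process stops after at most $R$ replacements. We then have \eqref{pairs}, and also
\begin{equation}\label{settled}
|\E f(\ell_1)g(\ell_2)h(\ell_3)|<2\epsilon
\end{equation}
for all $f,g,h$ as in Lemma \ref{biased} such that $f=X-p$ or $g=Y-q$.

\medskip\noindent\emph{Counting lines in the cell.} From now on, all implied constants are absolute. Insensitivity gives $Y(\ell_1)=Y(\ell_3)$ and $X(\ell_2)=X(\ell_3)$. By evenness, and by \eqref{settled} with $f=X-p$, $g=1$ and $h=Y$,
\[
b=\E X(\ell_1)Y(\ell_3)+O(\epsilon)=pq+O(\epsilon).
\]
Two more applications of \eqref{settled} show that, for every $h\colon[3]^m\to[-1,1]$,
\[
\E X(\ell_1)Y(\ell_2)h(\ell_3)=pq\,\E h(\ell_3)+O(\epsilon)=b\,\mu(h)+O(\epsilon).
\]
Let $D=X(\ell_1)Y(\ell_2)X(\ell_3)Y(\ell_3)$. This is the indicator of the event that all three points of $\ell$ lie in $X\cap Y$. Taking $h=X\cap Y$ and then $h=A$, we obtain
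\begin{equation}\label{cell}
\E D=b^2+O(\epsilon)\qquad\text{and}\qquad\E\,(A(\ell_3)-\rho)D=O(\epsilon).
\end{equation}
Let $\Lambda=\E A(\ell_1)A(\ell_2)A(\ell_3)$. There are two cases, according to the size of $\Lambda$.

\medskip\noindent\emph{Many lines.} Suppose that $\Lambda\geq\rho^3b^2/4$. If $c$ is small enough, then
\[
\Lambda-(\delta^3/8)\E D\geq\delta^3b^2/8-O(\epsilon)\geq\sigma' .
\]
Fix everything except the third segment $y\in[3]^s$ of $\ell$, in such a way that the conditional expectation of $A(\ell_1)A(\ell_2)A(\ell_3)-(\delta^3/8)D$ is at least $\sigma'$. The map that sends $(u,y)\in[3]\times[3]^s$ to $\ell_u$ is a subspace of dimension $1+s$. As functions of $y$, put
\[
A'=A(\ell_1)A(\ell_2)A(\ell_3),\qquad X'=X(\ell_1)X(\ell_3),\qquad Y'=Y(\ell_2)Y(\ell_3).
\]
Then $X'$ is 23-insensitive, $Y'$ is 13-insensitive, and $A'\leq X'Y'=D$. So (ii) holds with $n'=s$.

\medskip\noindent\emph{Few lines.} Suppose that $\Lambda<\rho^3b^2/4$. Let $D_0=A(\ell_1)A(\ell_2)$, and note that $D_0\leq D$. By \eqref{pairs} and \eqref{cell},
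\[
\E\,(A(\ell_3)-\rho)(D-D_0)=\rho\,\E D_0-\Lambda+O(\epsilon)\geq\rho^3b^2/2-O(\epsilon).
\]
The event $D-D_0$ splits into three parts, according to the value of the pair $(A(\ell_1),A(\ell_2))$. One of these parts, $D'$, contributes at least a third of the total. Since $\E D'\leq b^2+O(\epsilon)$ and $\rho\geq\delta$, it follows for small $c$ that
\[
\E\,(A(\ell_3)-\delta-\delta^3/12)D'\geq\delta^3b^2/12-O(\epsilon)\geq\sigma' .
\]
Fix everything except the second segment of $\ell$, in such a way that the corresponding conditional expectation is at least $\sigma'$. Write that segment as a word $x\in[3]^s$ by replacing $*$ by 3. Then $x$ is uniformly distributed, and $x\mapsto\ell_3$ is a subspace.

Every function of $\ell_2$ is 23-insensitive as a function of $x$, and every function of $\ell_1$ is 13-insensitive. Let $X'$ be the set of $x$ such that $X(\ell_3)Y(\ell_2)=1$ and $A(\ell_2)$ takes the value prescribed by $D'$. Let $Y'$ be the set of $x$ such that $Y(\ell_3)X(\ell_1)=1$ and $A(\ell_1)$ takes the value prescribed by $D'$. Then $X'$ is 23-insensitive, $Y'$ is 13-insensitive, and $D'=X'Y'$. With $A'=A(\ell_3)D'$, conclusion (i) holds with $n'=s$.

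In both cases $s\geq m^{1/5}\geq n^{1/N}$. Composing with the subspaces used earlier in the proof returns us to the original set $A$.
\end{proof}

\subsection{Iterating the proposition}

\begin{proof}[Proof of Theorem \ref{three}]
Let $A\subset[3]^n$ have density at least $\delta$. Then $(A,[3]^n,[3]^n)$ is a $(\delta/2,\delta/2)$-configuration. Apply Proposition \ref{step} repeatedly until (ii) has occurred $d$ times.

Conclusion (i) increases the first parameter, and conclusion (ii) takes it from $u$ to $u^3/8$. So the first parameter is always at least $\delta_*=(\delta/6)^{3^d}$. Since it is also less than 1, conclusion (i) cannot occur more than $12\delta_*^{-3}$ times in a row. The total number of steps is therefore at most $R=\lceil13d\delta_*^{-3}\rceil$. If the second parameter is $\sigma$, then each step replaces $\delta_*^3\sigma/100$ by at least its square. So the second parameter is always at least
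\[
\sigma_*=(\delta_*^3\delta/200)^{2^R}.
\]
The numbers $R$, $1/\delta_*$ and $1/\sigma_*$ are tame in $d+1/\delta$. Hence one value of $N$, tame in $d+1/\delta$, serves for every step, and all the steps can be carried out if $n\geq N^{N^R}$.

At the end we have a subspace $V$ and a non-empty set $A'$ such that $V([3]^d\times A')\subset A$. Fixing a point of $A'$ gives a $d$-dimensional subspace inside $A$.
\end{proof}

For colourings we combine the same iteration with colour focusing, in the manner of Graham and Solymosi \cite{GS06} and of \cite{JLLOS}. Note that a subspace of $[3]^n$ extends to a subspace of $[4]^n$ if we allow its variables to take the value 4.

\begin{proof}[Proof of Theorem \ref{colouring}]
Let $\chi$ be an $r$-colouring of $[4]^n$. For $j=0,\dots,r$ we construct a colour $\chi_j$, a subspace $V_j\colon[4]^{j+n_j}\to[4]^n$, and a configuration $(A_j,X_j,Y_j)$ in $[3]^{n_j}$, such that
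\begin{equation}\label{focus}
\chi\bigl(V_j(4^i,w,y)\bigr)=\chi_i\qquad\text{for all }0\leq i\leq j,\ w\in[3]^{j-i}\text{ and }y\in A_j .
\end{equation}
To begin, let $V_0$ be the identity, let $A_0$ be a largest colour class of $[3]^n$, with colour $\chi_0$, and let $X_0=Y_0=[3]^n$. This is a $(1/2r,1/2r)$-configuration.

Given stage $j$, apply Proposition \ref{step} until (ii) occurs. This gives a subspace $V$ and a configuration $(A',X_{j+1},Y_{j+1})$ such that $V([3]\times A')\subset A_j$. Put $V_{j+1}(x,u,y)=V_j(x,V(u,y))$. Let $\chi_{j+1}$ be the most frequent colour of $V_{j+1}(4^{j+1},y)$ as $y$ ranges over $A'$, and let $A_{j+1}$ be the set of $y\in A'$ that give this colour. Then \eqref{focus} holds at stage $j+1$. Passing from $A'$ to $A_{j+1}$ divides both parameters of the configuration by $r$.

The first parameter is always at least $(6r^2)^{-3^r}$. As in the previous proof, the number of steps, the reciprocal of the second parameter, and the value of $n$ that is needed are therefore all tame in $r$.

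There are $i<j$ with $\chi_i=\chi_j$. Take any $y\in A_r$. By \eqref{focus}, the points $V_r(4^i,u^{j-i},1^{r-j},y)$ with $u\in[4]$ form a monochromatic line.
\end{proof}

\section{A set with no line is not dense on any cell}

For the rest of the paper we fix $k\geq3$ and assume the hypothesis of Theorem \ref{general}: that $\MDHJ(k-1,d,\delta)$ is tame in $d+1/\delta$. The next lemma is the partitioning lemma of \cite{Pol12} (see also \cite{DKT14}). We include the proof in order to keep track of the bound.

\begin{lemma}\label{tile}
There is $n_0(d,\eta)$, tame in $d+1/\eta$, such that if $n\geq n_0(d,\eta)$, then every cell $B\subset[k]^n$ is a disjoint union of $d$-dimensional subspaces and a set of measure at most $\eta$.
\end{lemma}

\begin{proof}
Let $M=\MDHJ(k-1,d,\eta/2)$ and $m=\lceil4kM^2/\eta^2\rceil$. We first show that an $ij$-insensitive set $B'\subset[k]^m$ of density at least $\eta$ contains a $d$-dimensional subspace. Hide $M$ distinct variables in $[k]^m$. By Lemma \ref{hide}, this gives an $\eta/2$-even random $M$-dimensional subspace $V$. So for some $V$, the set $B'\circ V$ has density at least $\eta/2$ in $([k]\setminus\{j\})^M$. It therefore contains a $d$-dimensional subspace over the alphabet $[k]\setminus\{j\}$. By insensitivity, the variables of this subspace may also take the value $j$.

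Next suppose that $B\subset[k]^n$ is $ij$-insensitive. Let $R=\lceil\eta^{-1}(k(k+d))^m\rceil$, suppose that $n\geq mR$, and choose disjoint sets $I_1,\dots,I_R$ of $m$ coordinates each. We construct sets $B=B_0\supset B_1\supset\cdots$ such that $B\setminus B_r$ is a disjoint union of $d$-dimensional subspaces, and $B_r$ is $ij$-insensitive in the coordinates outside $I_1\cup\dots\cup I_r$.

If $\mu(B_r)\geq2\eta$, then for a proportion at least $\eta$ of the ways $z$ of fixing the coordinates outside $I_{r+1}$, the corresponding section of $B_r$ has density at least $\eta$. Each such section contains a $d$-dimensional subspace, and there are at most $(k+d)^m$ of those. So there is one subspace $W$ such that $Z=\{z:W\times\{z\}\subset B_r\}$ has density at least $\eta(k+d)^{-m}$. The set $Z$ is $ij$-insensitive outside $I_1\cup\dots\cup I_{r+1}$, so we may take $B_{r+1}=B_r\setminus(W\times Z)$. This removes a set of measure at least $1/R$. Hence $\mu(B_r)<2\eta$ for some $r\leq R$.

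Finally, a cell is an intersection of at most $\binom k2$ insensitive sets, one for each pair of letters. Almost partition the first of these sets into subspaces of large dimension, almost partition the second inside each of those subspaces, and continue. This composes the tame bound just obtained at most $\binom k2$ times, and leaves a set of measure at most $2\binom k2\eta$. Replacing $\eta$ by $\eta/k^2$ completes the proof.
\end{proof}

\begin{corollary}\label{spread}
Let $d=\DHJ(k,\delta)$, let $n\geq n_0(d,\eta)$, and suppose that $A\subset[k]^n$ contains no line. Then $\mu(A\cap B)\leq\delta\mu(B)+\eta$ for every cell $B$.
\end{corollary}

\begin{proof}
The set $A$ has density less than $\delta$ in each of the subspaces given by Lemma \ref{tile}.
\end{proof}

\section{Squaring the density}

We now carry out the argument sketched in the introduction. It uses the energy-increment proof of the weak regularity lemma of Frieze and Kannan \cite{FrK99}, and the averaging argument of Varnavides \cite{Var59}. The idea of applying a density theorem to a bounded model of a sparse set comes from the transference principle of Green and Tao \cite{GT08}. Here no pseudorandom majorant is given, and Corollary \ref{spread} supplies the bound on the model instead.

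\begin{proposition}\label{square}
For $0<\delta\leq1/8$, the number $\DHJ(k,16\delta^2)$ is tame in $\DHJ(k,\delta)+1/\delta$.
\end{proposition}

\begin{proof}
Put $d=\DHJ(k,\delta)$, $\alpha=16\delta^2$ and $\lambda=2/\alpha$, and let
\[
\theta=\frac{\delta}{2(k+1)^d},\qquad\epsilon=\frac{\theta}{k}\Bigl(\frac\alpha4\Bigr)^k,\qquad R=\lceil2\lambda/\epsilon^2\rceil,\qquad\eta=2^{-kR}\alpha/8 .
\]

Consider a set $A\subset[k]^m$ that contains no line, together with a partition $\mathcal B$ of $[k]^m$ generated by at most $kR$ insensitive sets. Every atom of $\mathcal B$ is a cell. Let $F=\E[A\mid\mathcal B]$, and define
\[
\Psi(A,\mathcal B)=\lambda\mu(A)-\|A-F\|_2^2 .
\]
We claim that there is $m_0$, tame in $d+1/\delta$, with the following property. If $m\geq m_0$ and $\Psi(A,\mathcal B)\geq1$, then there are a subspace $V$ of dimension at least $m^{1/5}$, and a partition $\mathcal B'$ generated by $\mathcal B\circ V$ and $k-1$ further insensitive sets, such that
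\begin{equation}\label{gain}
\Psi(A\circ V,\mathcal B')\geq\Psi(A,\mathcal B)+\epsilon^2/2 .
\end{equation}

The claim implies the proposition. Suppose that $n\geq m_0^{5^R}$, and that $A\subset[k]^n$ has density at least $\alpha$ and contains no line. With the trivial partition we have $\Psi\geq1$. We can apply the claim $R$ times, which gives $\Psi\geq1+\lambda$. But $\Psi$ is never more than $\lambda$.

We now prove the claim in three steps.

\medskip\noindent\emph{The set on which $F$ is large has density at least $2\delta$.} Since $\Psi\geq1$, we have $\mu(A)\geq\alpha/2$. Let $S=\{x:F(x)\geq\alpha/4\}$. Then $\mu(A\setminus S)\leq\alpha/4$, so $\mu(A\cap S)\geq\alpha/4$. On the other hand, $S$ is a disjoint union of at most $2^{kR}$ cells. If $m\geq n_0(d,\eta)$, then Corollary \ref{spread} gives
\[
\mu(A\cap S)\leq\delta\mu(S)+\alpha/8 .
\]
Hence $\mu(S)\geq\alpha/(8\delta)=2\delta$.

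\medskip\noindent\emph{The function $F$ has many lines.} Let $t=\lfloor m^{1/4}\rfloor$. This time a unit consists of a single $*$ followed by $k$ independent segments of length $t$. The $i$th segment is a uniformly random word over the alphabet $([k]\setminus\{i\})\cup\{*\}$. Hide $d$ independent units in $[k]^m$, and let $U$ be the random $d$-dimensional subspace whose wildcard sets are the stars of the $d$ units. By Lemma \ref{hide}, $U$ is $\eta'$-even, where $\eta'=d(kt+1)\sqrt{k/m}$. We take $m_0$ large enough that, for $m\geq m_0$,
\[
t\geq m^{1/5},\qquad d(kt+1)\leq m/2,\qquad\eta'\leq\delta/2\qquad\text{and}\qquad(\lambda+1)\eta'\leq\epsilon^2/2 .
\]

We have $\E\mu(S\circ U)\geq3\delta/2$, so $\mu(S\circ U)\geq\delta$ with probability at least $\delta/2$. When this happens, $S\circ U$ contains a line, by the definition of $d$. There are at most $(k+1)^d$ lines in $[k]^d$. So there is a fixed line $\tau$ in $[k]^d$ whose image $\ell$ under $U$ lies in $S$ with probability at least $\theta$. It follows that
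\[
\E\prod_{j=1}^kF(\ell_j)\geq\theta(\alpha/4)^k=k\epsilon,\qquad\text{whereas}\qquad\E\prod_{j=1}^kA(\ell_j)=0 .
\]
Replacing $F$ by $A$ one factor at a time, we find $i\in[k]$ and functions $g_j\in\{A,F\}$ such that
\begin{equation}\label{hybrid}
\Bigl|\E\,(A-F)(\ell_i)\prod_{j\neq i}g_j(\ell_j)\Bigr|\geq\epsilon .
\end{equation}

\medskip\noindent\emph{Refining the partition.} Fix a unit that corresponds to a wildcard of $\tau$, and condition on everything except its $i$th segment. Write that segment as a word $x\in[k]^t$ by replacing $*$ by $i$. Then $x$ is uniformly distributed, and $V(x)=\ell_i$ defines a $t$-dimensional subspace $V$, which depends on the data on which we conditioned. For each fixed $x$, the point $V(x)$ is obtained by hiding a word of length $d(kt+1)$. So $V$ is $\eta'$-even.

If $j\neq i$, then $\ell_j$ depends only on the word obtained from $x$ by changing every $i$ to $j$. So $G_j(x)=g_j(\ell_j)$ is an $ij$-insensitive function with values in $[0,1]$. It is an average of its level sets $\{G_j\geq u\}$, $u\in[0,1]$, which are also $ij$-insensitive. By \eqref{hybrid}, for each outcome of the conditioning we can therefore choose $ij$-insensitive sets $B_j\subset[k]^t$, for $j\neq i$, in such a way that
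\[
\Delta=\Bigl|\mu\Bigl(\bigl((A-F)\circ V\bigr)\prod_{j\neq i}B_j\Bigr)\Bigr|
\]
satisfies $\E\Delta\geq\epsilon$.

Let $\mathcal B'$ be generated by $\mathcal B\circ V$ and the sets $B_j$, and let $F'=\E[A\circ V\mid\mathcal B']$. Both $F\circ V$ and $\prod_{j\ne i}B_j$ are $\mathcal B'$-measurable. So $\|F'-F\circ V\|_2\geq\Delta$, and Pythagoras's theorem gives
\[
\|A\circ V-F'\|_2^2\leq\|(A-F)\circ V\|_2^2-\Delta^2 .
\]
Taking expectations and using the evenness of $V$, we obtain
\[
\E\,\Psi(A\circ V,\mathcal B')\geq\Psi(A,\mathcal B)-(\lambda+1)\eta'+\epsilon^2 .
\]
Hence \eqref{gain} holds for some $V$, which proves the claim.
\end{proof}

\section{Completing the proof}

\subsection{Proofs of Theorems \ref{general} and \ref{main}}

Let $\delta_j=2^{-2^j}/16$, so that $\delta_0=1/32$ and $\delta_{j+1}=16\delta_j^2$. Put $e_j=\DHJ(k,\delta_j)+1/\delta_j$. By Proposition \ref{square}, there is a constant $h'$ such that $e_{j+1}\leq E_{h'}(e_j)$ for every $j$. The number $e_0$ is finite by the density Hales--Jewett theorem, and depends only on $k$. So there is a constant $h''$ such that $e_j\leq T(h'j+h'')$ for every $j$.

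Given $0<\delta\leq1/4$, take $j=\lceil\log\log(1/\delta)\rceil$. Then $\delta_j\leq\delta$, so
\[
\DHJ(k,\delta)\leq e_j\leq T\bigl(C\log\log(1/\delta)\bigr)
\]
for a suitable $C$. This proves Theorem \ref{general}. Theorem \ref{three} says that its hypothesis holds when $k=4$, and Theorem \ref{main} follows. \qed

\subsection{Why does the argument stop here?}

The factor $\log\log(1/\delta)$ is the number of applications of Proposition \ref{square}. Each one costs at least an exponential, because Lemma \ref{tile} does: a random set of density $1/2$ in $[k]^n$ typically has no subspace of dimension much more than $\log n$. A tower of bounded height for four letters therefore seems to require a relative argument like that of \S3. By Theorem \ref{general}, such an argument, if it also produced $d$-dimensional subspaces at a tame cost, would give the bound $T(O(\log\log(1/\delta)))$ for five letters.

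The obstacle is the analogue of \eqref{settled}. Over three letters, the three factors in that estimate come from a pairwise connected distribution, and Theorem \ref{inverse} applies. Over four letters, a 14-insensitive set evaluated at $\ell_2$ and a 24-insensitive set evaluated at $\ell_1$ can both see exactly where the letter 3 occurs. They may then correlate through product functions that vary arbitrarily with the positions of the 3s. We do not know how to remove such correlations at only a polynomial cost in the dimension.

\end{document}
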